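\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\re}{{\mathbb R}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\co}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\scl}{\operatorname{sc}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
\newtheorem{defi}{Definition}

\title{Absolute continuity of anisotropic refinable measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A refinement equation with positive coefficients and a non-integer dilation matrix is solved by a self-affine measure, and it is an old problem to decide whether this measure has a density. We solve the problem, apart from a boundary case, for equations with algebraic parameters whose dilation matrix has eigenvalues of pairwise different moduli. The solution has a density if, on every sum of spectral subspaces, the Garsia entropy exceeds the logarithm of the determinant. It is singular if one of these inequalities is reversed. A similar criterion holds for densities in $L_2(\re^s)$.

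In particular, for distinct rational $\lambda_1,\ldots,\lambda_s\in(0,1)$ with product larger than $1/2$, the law of $\sum\pm(\lambda_1^n,\ldots,\lambda_s^n)$ has a square integrable density. The constant $1/2$ is sharp. We obtain the same conclusion for almost every parameter in this range.

\smallskip
\begin{flushright}
{\bf Classification (MSC): 28A80, 42A85, 42C40, 11J87}
\end{flushright}
\end{abstract}

\section{Introduction}\label{s.intr}

This paper concerns the refinement equation
\begin{equation}\label{eq.ref}
\varphi(x)\ =\ |\det M|\,\sum_{d\in D}p_d\,\varphi\bigl(M(x-d)\bigr),\qquad x\in\re^s ,
\end{equation}
where $D\subset\re^s$ is a finite set of digits, the weights $p_d$ are positive and sum to one, and $M$ is a real expanding matrix. Neither $M$ nor $D$ is assumed to be integer. Exactly one probability measure $\nu$ solves \eqref{eq.ref} in the sense of distributions. It is the law of $\sum_{j\ge0}M^{-j}d_j$, where the digits $d_j$ are chosen independently with probabilities $p_d$.

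We ask when $\nu$ is a function. Our main results, Theorems~\ref{th.ac} and~\ref{th.l2}, give the exact thresholds for absolute continuity and for a density in $L_2$. They hold when the parameters are algebraic and $M$ is completely anisotropic, i.e., its eigenvalues have pairwise different moduli. Exact overlaps are allowed.

The univariate model is the Bernoulli convolution, the law of $\sum\pm\lambda^n$. It is singular if $1/\lambda\in(1,2)$ is a Pisot number \cite{E39}, and has an $L_2$ density for almost all $\lambda\in(1/2,1)$ \cite{So95}. Hochman \cite{Ho} and Shmerkin \cite{Sh19} computed its dimension and its $L_q$ dimensions under a weak separation condition. Explicit absolutely continuous examples were found by Garsia \cite{Ga}, by Varj\'u \cite{Va}, and by Kittle and Kogler \cite{KK1,KK2}. For irreducible self-similar measures in $\re^s$, a conjecture recorded in \cite{KK1} predicts a density as soon as the entropy exceeds the rate of volume contraction.

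The anisotropic case $s\ge2$, which is our subject, is less well understood. Its model is the law $\nu_\lambda$ of
\begin{equation}\label{eq.bc}
\sum_{n\ge0}\pm\,(\lambda_1^n,\ldots,\lambda_s^n),\qquad \lambda_1,\ldots,\lambda_s\in(0,1)\ \hbox{ distinct},
\end{equation}
with independent fair signs. This measure is singular if $\lambda_1\cdots\lambda_s<1/2$. Shmerkin \cite{Sh06} studied the planar family for typical parameters by transversality. Hare and Sidorov \cite{HS} proved that the support has interior points if $\lambda_1\cdots\lambda_s\ge2^{-1/s}$. Dimension formulas are due to Rapaport \cite{Ra} and to Rapaport and Ren \cite{RR}. Solomyak \cite{So21} proved power Fourier decay for almost all parameters; see also \cite{FY} on decay without a rate. Together with the convolution argument of \cite{Sh14}, these results give absolute continuity for almost all $\lambda$ with $\lambda_1\cdots\lambda_s>1/2$, but they do not decide it for a given $\lambda$. The explicit anisotropic examples that we know from the literature are built from self-affine tiles \cite{LW}, their projections, or products of univariate measures.

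There are two difficulties. The first is that the $L_q$ theory of \cite{Sh19,CS} deals with similarities, whereas the powers of $M$ contract different directions at different rates. The second is that a dimension formula allows a subexponential error, which has to be removed to obtain a density. For typical parameters this is done by power Fourier decay, which is not known for rational ones.

For the first difficulty we adapt an idea of Charina and Protasov \cite{CP}. They computed the H\"older exponent for an integer anisotropic dilation by treating each spectral subspace of $M$ separately. They compared a growth rate attached to that subspace with the expansion of $M$ on it, and took the worst subspace. We attach a growth rate to every sum of spectral subspaces and argue by induction. The key point is that, over a long range of scales, any displacement acts as a displacement along a single spectral subspace. For the second difficulty we use the Subspace Theorem and an entropy argument.

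Section~\ref{s.not} fixes the notation. In section~\ref{s.main} we state the results, give examples, and reduce the proofs to Theorems~\ref{th.dim} and~\ref{th.core}. These two theorems are proved in sections~\ref{s.dim} and~\ref{s.core}.

\section{Background and notation}\label{s.not}

We write $|x|$ for the maximum norm and $\langle y\rangle$ for the distance from $y\in\re$ to $\z$. Integer parts of vectors are taken coordinatewise. For a discrete measure $\mu$ we put $\|\mu\|^2=\sum_x\mu(\{x\})^2$, and $H$ is the Shannon entropy. For a random vector $Z$ we put $\widehat Z(\xi)=\E\, e^{-2\pi i\,\xi\cdot Z}$, and similarly for measures. The positive constants $c,C$ may change from line to line. Unless stated otherwise, they depend only on the equation under consideration.

\subsection{Spectral subspaces and entropies}

Eigenvalues of pairwise different moduli are real, so after a change of basis
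\begin{equation}\label{eq.M}
M={\rm diag}(\beta_1,\ldots,\beta_s),\qquad |\beta_1|>\cdots>|\beta_s|>1 .
\end{equation}
We assume \eqref{eq.M} throughout. The spectral subspaces $J_1,\ldots,J_s$ are then the coordinate axes. The equation is called \emph{algebraic} if all entries of $M$ and of the digits are algebraic numbers. The change of basis can be chosen to preserve this property.

The letter $I$ denotes a nonempty subset of $\{1,\ldots,s\}$, and $\pi_I$ is the projection onto $\bigoplus_{i\in I}J_i$. We put
$$
\chi_I=\sum_{i\in I}\log|\beta_i|,\qquad \chi=\log|\det M| .
$$
Let $\Delta=\sum p_d\delta_d$, and let $\Delta_n$ be the law of $\sum_{j<n}M^{-j}d_j$. The \emph{Garsia entropy} and the \emph{collision entropy} on $\bigoplus_{i\in I}J_i$ are
$$
h_I=\lim_{n\to\infty}\frac{H(\pi_I\Delta_n)}n,\qquad
h^{(2)}_I=\lim_{n\to\infty}\frac{-\log\|\pi_I\Delta_n\|^2}n .
$$
Both numerators are subadditive, so the limits exist and are infima. Kingman's subadditive ergodic theorem gives, for every $\varepsilon>0$,
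\begin{equation}\label{eq.smb}
\Delta_n\Bigl\{x:\ e^{-n(h_I+\varepsilon)}\le(\pi_I\Delta_n)(\{\pi_Ix\})\le e^{-n(h_I-\varepsilon)}\Bigr\}\ \longrightarrow\ 1 .
\end{equation}

\subsection{Boxes and $L_2$ norms}

The \emph{boxes of level $n$} are the sets $M^{-n}(z+[0,1)^s)$, $z\in\z^s$. Let $\phi_n$ be the indicator of $M^{-n}[0,1)^s$ multiplied by $e^{n\chi}$. For a finite measure $\mu$ put $K_n(\mu)=\|\mu*\phi_n\|_{L_2}^2$. If $\mu$ is the law of $Z$, we write $K_n(Z)$. With an independent copy $Z'$ of $Z$,
\begin{equation}\label{eq.K}
K_n(Z)=\int|\widehat Z(\xi)|^2\,\Psi(M^{-n}\xi)\,d\xi=e^{n\chi}\,\E\,\Lambda\bigl(M^n(Z-Z')\bigr),
\end{equation}
where $\Lambda(x)=\prod_i(1-|x_i|)_+$ and $\Psi=\widehat\Lambda\ge0$. We use three standard facts.

\textbf{a)} $K_n^{1/2}$ is a translation invariant seminorm. Hence adding an independent summand does not increase $K_n(Z)$. We have $K_n(Z)\le e^{n\chi}$, and $K_n(Z)\ge c$ if $|Z|\le C$.

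\textbf{b)} For each fixed $a>0$, by the Cauchy--Schwarz inequality,
$$
K_n(Z)\ \asymp\ e^{n\chi}\sum_{G\ {\rm of\ level}\ n}\Prob(Z\in G)^2\ \asymp\ e^{n\chi}\,\Prob\bigl(|M^n(Z-Z')|\le a\bigr).
$$

\textbf{c)} The integral of $|\widehat Z|^2$ over any translate of $M^n[0,1]^s$ is at most $CK_n(Z)$. Indeed, translating $\Psi$ in \eqref{eq.K} multiplies $\Lambda$ by a function of modulus one.

\subsection{Randomly thinned equations}

Let $0<\theta\le1$, and let $\omega=(\omega_j)_{j\in\z}$ be independent $\{0,1\}$-valued variables with mean $\theta$. We denote the expectation in $\omega$ by $\E_\omega$, and the shift by $(\sigma\omega)_j=\omega_{j+1}$. For fixed $\omega$ consider the random vector
$$
Y_n(\omega)=\sum_{0\le j<n}\omega_jM^{-j}d_j .
$$

\begin{defi}\label{d.adm}
The triple $(M,\Delta,\theta)$ is \emph{admissible} if all $\beta_i$ are positive, $0\in D$, and the following hold for every $I$.

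(i) There is $C$ such that, for infinitely many $n$, the sums $\sum_{j<n}M^{-j}d_j$ given by distinct strings in $(\pi_ID)^n$ are at least $e^{-Cn}$ apart.

(ii) $-\theta\log\|\pi_I\Delta\|^2>\chi_I$.
\end{defi}

The \emph{mask} is $m=\widehat\Delta$. We also put
$$
q(t)=\Bigl(\sum_{d\in D}\langle d\cdot t\rangle^2\Bigr)^{1/2},\qquad Q(\xi)=\sum_{j\ge0}q(M^{-j}\xi)^2 .
$$
The function $q$ is even and subadditive. If $0\in D$, then
\begin{equation}\label{eq.mask}
1-|m(t)|^2=\sum_{d,d'\in D}p_dp_{d'}\bigl(1-\cos2\pi(d-d')\cdot t\bigr)\ \asymp\ q(t)^2 .
\end{equation}

\section{Absolutely continuous solutions}\label{s.main}

We first state the two criteria, and then the two results on which they rest. Special cases are collected in subsection~\ref{ss.spec}, and the argument is outlined in subsection~\ref{ss.road}.

\begin{theorem}\label{th.ac}
Let equation \eqref{eq.ref} be algebraic and satisfy \eqref{eq.M}. If
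$$
\min_I\ \frac{h_I}{\chi_I}\ >\ 1,
$$
then $\nu$ has a density, which belongs to $L_p(\re^s)$ for some $p>1$. If this minimum is smaller than one, then $\nu$ is singular.
\end{theorem}

\begin{theorem}\label{th.l2}
Under the same assumptions, $\nu$ has a density in $L_2(\re^s)$ if $\min_Ih^{(2)}_I/\chi_I>1$. It has no such density if this minimum is smaller than one.
\end{theorem}

The first ingredient needs no arithmetic assumption.

\begin{theorem}\label{th.dim}
If $(M,\Delta,\theta)$ is admissible, then $\E_\omega\bigl|\log K_n(Y_n(\omega))\bigr|=o(n)$. In particular,
\begin{equation}\label{eq.subexp}
\int_{|\xi|\le R}|\widehat\nu(\xi)|^2\,d\xi\ =\ R^{\,o(1)},\qquad R\to\infty .
\end{equation}
\end{theorem}

The second ingredient removes the subexponential factor.

\begin{theorem}\label{th.core}
Let $(M,\Delta,\theta)$ be admissible and algebraic. There are a function $U\ge0$ and $c_0>0$ with $|m|^2\le\exp(-U-c_0q^2)$ and with the following property. For every $c>0$ there is $\eta\in(0,1]$ such that
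$$
\E_\omega\Bigl[\Bigl(\int_{\re^s}\exp\Bigl(-\sum_{j\ge0}\omega_jU(M^{-j}\xi)-cQ(\xi)\Bigr)d\xi\Bigr)^{\eta}\,\Bigr]<\infty .
$$
\end{theorem}

\begin{remark}
The value $s=1$ is allowed because Theorem~\ref{th.dim} is proved by induction on $s$. For $s=1$, estimate \eqref{eq.subexp} is due to Shmerkin \cite{Sh19}. We do not treat the boundary case in which the minimum equals one, nor matrices with two eigenvalues of the same modulus. The proof of Theorem~\ref{th.core} is ineffective, so it gives no explicit bound for the norm of the density.
\end{remark}

\subsection{Special cases and examples}\label{ss.spec}

\noindent\textbf{Bernoulli convolutions in $\re^s$.}

\begin{cor}\label{c.bc}
Let $\lambda_1,\ldots,\lambda_s\in(0,1)$ be distinct algebraic numbers, none of which is a root of a nonzero polynomial with coefficients $0,\pm1$. For instance, they may be any distinct rationals. If $\lambda_1\cdots\lambda_s>1/2$, then $\nu_\lambda$ has a density in $L_2(\re^s)$. If $\lambda_1\cdots\lambda_s>2^{-1/2}$, then the density is continuous, and the support has interior points.
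\end{cor}

\begin{proof}
Here $h_I^{(2)}=\log2$ for every $I$, so the first claim follows from Theorem~\ref{th.l2}. For the second, split \eqref{eq.bc} into even and odd $n$. Both parts have $L_2$ densities by the first claim applied to $\lambda_1^2,\ldots,\lambda_s^2$, and a convolution of two $L_2$ functions is continuous.
\end{proof}

\begin{ex}
Let $\lambda_i=\frac{n+i-1}{n+i}$, so that the product is $\frac n{n+s}$. Then $\nu_\lambda$ has an $L_2$ density for $n>s$ and is singular for $n<s$. In the plane, the first example with $n>s$ is $(\frac34,\frac45)$. For $(\frac89,\frac9{10},\frac{10}{11})$ the density is continuous, although the product $\frac8{11}$ is below the bound $2^{-1/3}$ of \cite{HS}.
\end{ex}

\noindent\textbf{The role of the minimum.} The inequality on the whole space does not suffice.

\begin{ex}
Let $M={\rm diag}(4,\frac{11}{10})$, and let $\Delta$ be uniform on $\{0,1\}\times\{0,\ldots,9\}$. There are no exact overlaps, so the entropy on $\re^2$ is $\log20>\chi$. On $J_1$ it is $\log2<\log4$, and $\nu$ is singular.
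\end{ex}

\noindent\textbf{Typical parameters.} Theorem~\ref{th.dim} and the splitting used in \cite{Sh14} give the $L_2$ theorem of \cite{So95} in every dimension.

\begin{cor}\label{c.ae}
For almost every $\lambda\in(0,1)^s$ with $\lambda_1\cdots\lambda_s>1/2$, the measure $\nu_\lambda$ has a density in $L_2(\re^s)$.
\end{cor}

\begin{proof}
We use two known facts. By \cite{Ho} (see also \cite[Section~1.2]{Sh19}), for almost every $x\in(1/2,1)$ there is $C$ such that, for infinitely many $n$, all nonzero polynomials of degree at most $n$ with coefficients $0,\pm1$ have modulus at least $e^{-Cn}$ at $x$. By \cite{So21}, for almost every $\lambda\in(0,1)^s$ there is $\alpha>0$ with $\widehat\nu_\lambda(\xi)=O(|\xi|^{-\alpha})$. So we may assume the first property for each $\lambda_i$, and the second for $(\lambda_1^N,\ldots,\lambda_s^N)$ for all $N$.

Choose $N$ with $(N-1)\log2>N\chi$. Write $\nu_\lambda=\nu'*\nu''$, where $\nu''$ collects the terms of \eqref{eq.bc} with $N\mid n$. Up to a translation, $\nu'$ comes from an admissible triple with dilation $M^N$, with $2^{N-1}$ digits, and with $\theta=1$. So $\nu'$ satisfies \eqref{eq.subexp}, while $\widehat{\nu''}$ has power decay. Summing over dyadic shells gives $\widehat\nu_\lambda\in L_2$.
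\end{proof}

\subsection{Road map of the proofs}\label{ss.road}

\emph{Step 1.} If $K_n$ grew exponentially, separation would produce a well spread random vector $X$ such that adding many copies of $X$ hardly decreases $K_n$. This is the strategy of Hochman \cite{Ho} and Shmerkin \cite{Sh19}.

\emph{Step 2.} On many ranges of scales, the sum of these copies fills a segment parallel to one of the $J_i$. There the growth rate drops to that of the remaining coordinates, which is zero by induction. This proves Theorem~\ref{th.dim}. For entropy, an induction over coordinate projections was carried out by Rapaport \cite{Ra}.

\emph{Step 3.} We split the set of frequencies $\{Q\le k\}$ into $e^{o(k)}$ classes, within each of which the differences occupy only $O(k)$ scales. We round orbits to integers, as in the Erd\H os--Kahane argument \cite{E40,Ka}, and apply the Subspace Theorem. For its use on powers of algebraic numbers modulo one, see \cite{CZ}.

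\emph{Step 4.} A class may be spread over far more than $k$ scales. We add randomly rescaled copies of it, which moves all its entropy into $O(k)$ consecutive scales. The error in Theorem~\ref{th.dim} then becomes $e^{o(k)}$, and Theorem~\ref{th.core} follows.

\subsection{Proofs of Theorems~\ref{th.ac} and~\ref{th.l2}}\label{ss.red}

We deduce both theorems from Theorem~\ref{th.core}. Writing $\nu$ as an average of random convolutions is a device taken from \cite{SSS}. Absolute values $|\cdot|_v$ on number fields are normalized to satisfy the product formula.

\begin{lemma}\label{l.gap}
Let the equation be algebraic and $\varepsilon>0$. If $N$ is large and $N'\ge(1+\varepsilon)N$, then the pair $(M^{N'},\Delta_N)$ satisfies condition {\rm(i)} of Definition~\ref{d.adm} for every $I$.
\end{lemma}

\begin{proof}
It suffices to prove the separation for all $n$ in each single coordinate. Let $\lambda=1/\beta_i$, and let $E$ be the set of $i$-th coordinates of $D-D$. Work in a number field containing $\lambda$ and $E$. Let $S$ be a finite set of places, including the archimedean ones, outside which $\lambda$ is a unit and $E$ is integral.

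Suppose that a finite sum $\sum_{r\ge0}y_r\lambda^{rN'}$ vanishes, where each $y_r$ has the form $\sum_{j<N}e_j\lambda^j$ with $e_j\in E$, and $y_0\ne0$. If $|\lambda|_v<1$, this relation gives $|y_0|_v\le C|\lambda|_v^{N'}$. At the other places of $S$ we have $|y_0|_v\le(CN)^C|\lambda|_v^N$, and outside $S$ we have $|y_0|_v\le1$. The product formula yields
$$
1\le(CN)^C\,\Bigl(\prod_{|\lambda|_v>1}|\lambda|_v\Bigr)^{N-N'} .
$$
The product in brackets exceeds one, so this fails for large $N$. Thus distinct strings give distinct sums.

Finally, a nonzero number $\sum_{j<n}e_j\lambda^j$ has absolute value at most $C^n$ on $S$ and at most one elsewhere. By the product formula its modulus is at least $e^{-Cn}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.l2}]
If $\nu$ has an $L_2$ density, then so has $\pi_I\nu$, since the support is compact. The quantity $K_n$ of $\pi_I\nu$, formed in $\bigoplus_{i\in I}J_i$, is then bounded. By b) it is at least $ce^{n\chi_I}\|\pi_I\Delta_n\|^2$. Hence $h_I^{(2)}\ge\chi_I$.

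Conversely, let $h_I^{(2)}>(1+2\varepsilon)\chi_I$ for all $I$. Translating $D$ only translates $\nu$, so assume $0\in D$. Take a large $N$ and an even $N'\in[(1+\varepsilon)N,(1+2\varepsilon)N]$. By Lemma~\ref{l.gap}, the triple $(M^{N'},\Delta_N,1)$ is admissible. Theorem~\ref{th.core} with $c=c_0$ shows that the measure $\tilde\nu$ generated by $M^{N'}$ and $\Delta_N$ has its Fourier transform in $L_2$. Since $\tilde\nu$ is a convolution factor of $\nu$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.ac}]
Let $h_I<\chi_I$. By \eqref{eq.smb}, the measure $\pi_I\nu$ gives mass $1-o(1)$ to a set of volume at most $Ce^{n(h_I+\varepsilon-\chi_I)}$. Hence $\pi_I\nu$ is singular, and so is $\nu$.

Now let $h_I>\chi_I$ for all $I$. Choose $\varepsilon$ so small that $(1-\varepsilon)(h_I-2\varepsilon)>(1+2\varepsilon)\chi_I$ for all $I$. Assume $0\in D$, and take $N$, $N'$ and $\tilde\nu$ as in the previous proof. Let $\cT$ be the intersection over $I$ of the sets in \eqref{eq.smb} with $n=N$, and let $\zeta=\exp(-N\max_Ih_I)$. Define $\theta\in(0,1)$ and probability measures $\Delta^1,\Delta^0$ by
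$$
\theta\Delta^1=(1-\zeta)\,\Delta_N|_{\cT}+\zeta\,\Delta_N|_{\cT^c},\qquad \Delta_N=\theta\Delta^1+(1-\theta)\Delta^0 .
$$
Both measures have the same support as $\Delta_N$. For large $N$ we have $\theta\ge1-\varepsilon$, and the atoms of $\pi_I\Delta^1$ are at most $e^{-N(h_I-2\varepsilon)}$. Hence $(M^{N'},\Delta^1,\theta)$ is admissible. Let $q,Q,U$ refer to this triple.

Let $\nu_\omega$ be the law of $\sum_{j\ge0}M^{-jN'}y_j$, where the $y_j$ are independent with laws $\Delta^{\omega_j}$. Then $\tilde\nu=\E_\omega\nu_\omega$. By \eqref{eq.mask}, $|\widehat{\Delta^0}|^2\le e^{-cq^2}$. Therefore
$$
|\widehat\nu_\omega(\xi)|^2\le\exp\Bigl(-\sum_{j\ge0}\omega_jU(M^{-jN'}\xi)-cQ(\xi)\Bigr).
$$
By Theorem~\ref{th.core}, $\nu_\omega$ has almost surely a density $f_\omega$, and $\E_\omega\|f_\omega\|_{L_2}^{2\eta}<\infty$. H\"older's inequality gives $\int f_\omega^{1+\eta}\le\|f_\omega\|_{L_2}^{2\eta}$. So $\tilde\nu$, and with it $\nu$, has a density in $L_{1+\eta}$.
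\end{proof}

\section{Growth of $L_2$ norms along spectral subspaces}\label{s.dim}

In this section and the next, the triple $(M,\Delta,\theta)$ is admissible.

\subsection{Auxiliary results for Theorem~\ref{th.dim}}

The first lemma bounds $K_n$ by a product over ranges of scales. We write $K_n(Z\,|\,\cF)$ for $K_n$ of the conditional law.

\begin{lemma}\label{l.prod}
Let $0=n_0<\cdots<n_{T-1}\le n_T$, and let $\cF_0\subset\cdots\subset\cF_T$ be $\sigma$-algebras on a finite probability space. Let $Z_*$ be $\cF_0$-measurable, let $Z_a$ be $\cF_{a+1}$-measurable with $|Z_a|\le C_0$, and let $\cG\in\cF_T$. Let $\mu$ be the law of $Z_*+\sum_{a<T}M^{-n_a}Z_a$ restricted to the event $\cG$, without normalization. Then
$$
K_{n_T}(\mu)\ \le\ C^T\,\max_{\cG}\ \prod_{a<T}K_{n_{a+1}-n_a}(Z_a\,|\,\cF_a),
$$
where $C$ depends only on $M$ and $C_0$.
\end{lemma}

\begin{proof}
By a), we may assume that $\cF_0$ is trivial and $Z_*=0$. The case $T=1$ is clear. For $T>1$ and a box $G$ of level $n_1$, let $\mu_G$ be the part of $\mu$ on which $Z_0\in G$. The function $\mu_G*\phi_{n_T}$ is supported in a bounded concentric dilate of $G$. Hence $K_{n_T}(\mu)\le C\sum_GK_{n_T}(\mu_G)$.

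For an atom $F$ of $\cF_1$, let $\mu^F$ be the conditional law of $\sum_{a\ge1}M^{n_1-n_a}Z_a$ given $F$, restricted to $\cG$. Then $\mu_G$ is a combination of translates of the measures $M^{-n_1}\mu^F$, with total weight $\Prob(Z_0\in G)$. By a) and b),
$$
K_{n_T}(\mu)\le C\sum_G\Prob(Z_0\in G)^2\,e^{n_1\chi}\max_FK_{n_T-n_1}(\mu^F)\le CK_{n_1}(Z_0)\max_FK_{n_T-n_1}(\mu^F).
$$
Induction on $T$ completes the proof.
\end{proof}

Put $g_n(\omega)=\log K_n(Y_n(\omega))$. We have $-C\le g_n\le n\chi$, and Lemma~\ref{l.prod} gives $g_{n+n'}\le g_n+g_{n'}\circ\sigma^n+C$. By Kingman's theorem, $g_n/n$ converges almost surely and in mean to a constant $\rho\ge0$. Moreover,
\begin{equation}\label{eq.unif}
\varepsilon_N(\omega):=\max_{0\le j\le j'\le N}\bigl(g_{j'-j}(\sigma^j\omega)-\rho\,(j'-j)\bigr)\ge0\quad\hbox{satisfies}\quad\E_\omega\varepsilon_N=o(N).
\end{equation}
Indeed, given $\delta>0$, fix $n$ with $\E_\omega g_n+C\le(\rho+\delta)n$, and cut $[j,j')$ at the multiples of $n$. This bounds $\varepsilon_N$ by $\delta N+C(n)$ plus twice the largest modulus of a partial sum of the centered variables $g_n\circ\sigma^{an}$, $a\le N/n$. These variables are bounded and independent, so the last term has expectation $O(\sqrt N)$.

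Let $\pi^{(i)}$ be the projection that deletes the $i$-th coordinate. The projected triple is admissible. We denote its quantities by $K_n^{(i)}$, $\rho^{(i)}$ and $\varepsilon_N^{(i)}$. For $s=1$ they are $1$, $0$ and $0$. The next lemma is where the anisotropy is used.

\begin{lemma}\label{l.seg}
There is $c_1>0$ with the following property. Let $L$ be large, $L_1=\lfloor c_1L\rfloor$, and $|M^Lw|<1\le|M^Nw|$. Then there are an index $i$ and integers $j\in[0,N-L_1]$ and $k\in[1,\beta_s^{L/3}]$ such that, for $S$ uniform on $\{0,\ldots,k-1\}$, we have $|SM^jw|\le1$ and
$$
K_{L_1}(Y+SM^jw)\ \le\ C\,K^{(i)}_{L_1}(\pi^{(i)}Y)
$$
for every $Y$ independent of $S$ with $|Y|\le C_0$. Here $C=C(M,C_0)$.
\end{lemma}

\begin{proof}
Let $j_0\in[L,N)$ be the largest integer with $|M^{j_0}w|<1$. Put $L'=L\log\beta_s/(4\log\beta_1)$ and $f_i(x)=\log|w_i|+x\log\beta_i$. On $[j_0-L',j_0]$ we have
$$
-(L'+1)\log\beta_1\le\max_if_i<0 .
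$$
One function $f_i$ realizes the maximum on a subinterval of length at least $L'/s$. Let $j$ be an integer nearest to its midpoint. Since the slopes are distinct, $f_i(j)-f_{i'}(j)\ge cL$ for all $i'\ne i$. So for small $c_1$,
$$
j+L_1\le j_0,\qquad f_i(j+L_1)<0,\qquad f_{i'}(j+L_1)\le f_i(j)\quad(i'\ne i).
$$
Put $k=\lfloor e^{-f_i(j)}\rfloor$. Then $1\le k\le\beta_1^{L'+1}\le\beta_s^{L/3}$ and $|SM^jw|\le1$.

For $i'\ne i$, the $i'$-th coordinate of $SM^jw$ has modulus at most $\beta_{i'}^{-L_1}$. The $i$-th coordinate is uniform on a progression of $k$ terms with step $e^{f_i(j)}\in[\frac1{2k},\beta_i^{-L_1}]$. So it gives mass at most $4\beta_i^{-L_1}$ to each interval of length $\beta_i^{-L_1}$. Consequently, for a box $G$ of level $L_1$ with concentric triple $3G$,
$$
\Prob(Y+SM^jw\in G)\le4\beta_i^{-L_1}\,\Prob\bigl(\pi^{(i)}Y\in\pi^{(i)}(3G)\bigr).
$$
At most $C\beta_i^{L_1}$ boxes with a given projection carry any mass. Squaring, summing over $G$ and using b), we obtain the claim.
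\end{proof}

\subsection{Proof of Theorem~\ref{th.dim}}

We must show that $\rho=0$. Then \eqref{eq.subexp} follows from c), because $|\widehat\nu|\le|\widehat{Y_n(\omega)}|$ for every $\omega$. By induction on $s$, all $\rho^{(i)}$ vanish. Suppose that $\rho>0$.

Let $n\to\infty$ along the sequence in Definition~\ref{d.adm}\,(i) for $I=\{1,\ldots,s\}$. Fix $C_2$ such that $\beta_s^{-C_2n}$ is smaller than the separation $e^{-Cn}$ there. Let $N$ be a large integer, chosen below and independent of $n$. Put $T=\lceil C_2n/N\rceil$ and $\ell=TN$. The asymptotic statements below hold on sets of $\omega$ whose probability tends to one. We fix such an $\omega$ and put $Y=Y_\ell(\sigma^n\omega)$.

\smallskip
\emph{Step 1. A spread vector that does not smooth $Y$.} Let $Y_n,Y_n'$ be independent copies of $Y_n(\omega)$. Let $X$ have the law of $M^n(Y_n-Y_n')$ conditioned on having norm at most $C_3$, where $C_3$ is a large constant. By b), the probability of this condition is comparable to $e^{g_n(\omega)-n\chi}$, and hence is at least $ce^{-n\chi}$.

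By separation and the Cauchy--Schwarz inequality, $Y_n-Y_n'$ falls into a given translate of a box of level $n+\ell$ with probability at most $\|\Delta\|^{2(\omega_0+\cdots+\omega_{n-1})}$. So condition (ii) gives $c_2>0$, independent of $N$, such that
\begin{equation}\label{eq.frost}
\Prob\bigl(X\in x+M^{-\ell}[0,1)^s\bigr)\le e^{-c_2\ell}\qquad\hbox{for all }x .
\end{equation}

Apply \eqref{eq.K} to $Y_{n+\ell}(\omega)=Y_n+M^{-n}Y$. Only pairs with $|M^n(Y_n-Y_n')|\le C_3$ contribute, so
$$
e^{g_{n+\ell}(\omega)}\ \le\ Ce^{g_n(\omega)}\int|\widehat X|\,|\widehat Y|^2\,\Psi(M^{-\ell}\xi)\,d\xi .
$$
The measure $|\widehat Y|^2\Psi(M^{-\ell}\xi)\,d\xi$ has total mass $K_\ell(Y)=e^{\rho\ell+o(\ell)}$. Thus the mean of $|\widehat X|$ with respect to it is at least $e^{-o(\ell)}$. Let $X_1,X_2,\ldots$ be copies of $X$, independent of each other and of $Y$. By Jensen's inequality, for each fixed $R$,
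\begin{equation}\label{eq.lower}
K_\ell(Y+X_1+\cdots+X_R)\ \ge\ e^{\rho\ell-o(\ell)} .
\end{equation}

\smallskip
\emph{Step 2. The vector $X$ is spread on many ranges of scales.} Put
$$
\kappa=\min\Bigl\{\frac12,\frac{c_2}{6\chi}\Bigr\},\qquad L=\lfloor\kappa N\rfloor,\qquad R=\lfloor\beta_s^L\rfloor .
$$
Expand $X$ greedily, coordinate by coordinate, as
$$
X=X^*+\sum_{a=0}^{T}M^{-aN}W_a .
$$
Here $X^*=M^{-L}\lfloor M^LX\rfloor$, all $W_a$ lie in $M^{-L}[0,1)^s$, and $W_a\in M^{-N-L}\z^s$ for $a<T$. Each $W_a$ with $a<T$ takes at most $2^se^{N\chi}$ values. We call $(X^*,W_0,\ldots,W_{a-1})$ the past of $a$.

An index $a<T$ is \emph{spread} if two independent copies $W,W'$ of $W_a$, conditioned on the past, satisfy $|M^N(W-W')|\ge1$ with probability at least $\kappa/2$. If $a$ is not spread, there is a point $w_a$, determined by the past, such that the event $|M^N(W_a-w_a)|\ge1$ has conditional probability less than $\kappa/2$. We call $a$ \emph{deviant} if this event occurs. At an index that is neither spread nor deviant, $W_a$ has at most $3^se^{L\chi}$ possible values, given the past.

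By the Azuma--Hoeffding inequality, more than $\kappa T$ indices are deviant with probability at most $e^{-\kappa^2T/2}$. The number of strings $(X^*,W_0,\ldots,W_{T-1})$ with at most $\kappa T$ spread and at most $\kappa T$ deviant indices is at most
$$
C(N)\,2^T\,(3^se^{L\chi})^T\,(2^se^{N\chi})^{2\kappa T}\ \le\ C(N)\,e^{3c_2\ell/4},
$$
if $N$ is large. By \eqref{eq.frost}, each string has probability at most $e^{-c_2\ell}$.

Let $\cG$ be the event that each of $X_1,\ldots,X_R$ has more than $\kappa T$ spread indices. We have shown that $\Prob(\cG^c)\le e^{-c(N)\ell}$ for large $\ell$. Call an index \emph{rich} if it is spread for at least $\kappa R/2$ of the copies. On $\cG$, at least $\kappa T/2$ indices are rich.

\smallskip
\emph{Step 3. The gain at a rich index.} Let $W_{t,a}$ be the terms in the expansion of $X_t$. Write $Y=\sum_{a<T}M^{-aN}Y^a$, where $Y^a$ has the law of $Y_N(\sigma^{n+aN}\omega)$, and put $Y^T=0$. Define
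$$
Z_a=Y^a+\sum_{t\le R}W_{t,a},\qquad 0\le a\le T .
$$
Since $R\beta_s^{-L}\le1$, these vectors are bounded independently of $N$. Let $\cF_a$ be generated by $Y^0,\ldots,Y^{a-1}$ and by the pasts of $a$ for all copies. Given $\cF_a$, the summands of $Z_a$ are independent. Put $\bar\varepsilon_N=2\varepsilon_N+\sum_i\varepsilon_N^{(i)}$. By a), for every $a<T$,
\begin{equation}\label{eq.any}
\log K_N(Z_a\,|\,\cF_a)\le\rho N+\bar\varepsilon_N(\sigma^{n+aN}\omega).
\end{equation}

Let $a$ be rich, and condition on $\cF_a$. For any random vector $W$,
$$
|\widehat W(\xi)|^2\le\exp\bigl(-\E\,(1-\cos2\pi\,\xi\cdot(W-W'))\bigr).
$$
Multiply these bounds over the spread copies, and keep only the differences $w=W-W'$ with $|M^Nw|\ge1$. By Jensen's inequality, $\prod_t|\widehat W_{t,a}(\xi)|^2$ is at most an average of the functions
$$
\exp\bigl(-R'(1-\cos2\pi\,\xi\cdot w)\bigr),\qquad R'=\kappa^2R/4,\qquad|M^Lw|<1\le|M^Nw| .
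$$
For such a $w$ take $i,j,k,S$ from Lemma~\ref{l.seg}. Considering separately $\langle y\rangle\le\frac1{2k}$ and $\langle y\rangle>\frac1{2k}$, we get
$$
\exp\bigl(-R'(1-\cos2\pi y)\bigr)\le3|\widehat S(y)|^2+e^{-2R'/k^2}.
$$
Since $R'/k^2\ge c\beta_s^{L/3}$, the last term is below $e^{-N\chi}$ for large $N$. So \eqref{eq.K} and a) give
$$
K_N(Z_a\,|\,\cF_a)\le\max_w\bigl(3K_N(Y^a+Sw)+1\bigr)\le C\max_wK_N(Y^a+Sw).
$$
Apply Lemma~\ref{l.prod} to $Y^a+Sw$ with the ranges $[0,j)$, $[j,j+L_1)$ and $[j+L_1,N)$, omitting empty ones, and assign $Sw$ to the middle range. We use Lemma~\ref{l.seg} and $\rho^{(i)}=0$ on the middle range, and \eqref{eq.unif} on all three. This gives
\begin{equation}\label{eq.rich}
\log K_N(Z_a\,|\,\cF_a)\le\rho\,(N-L_1)+\bar\varepsilon_N(\sigma^{n+aN}\omega)+C .
\end{equation}

\smallskip
\emph{Step 4. The contradiction.} Let $\mu$ be the law of $Y+X_1+\cdots+X_R$ restricted to $\cG$. Apply Lemma~\ref{l.prod} to $Z_0,\ldots,Z_T$, with $n_a=aN$ for $a\le T$ and $n_{T+1}=\ell$. The last factor is at most one. By \eqref{eq.any} and \eqref{eq.rich},
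$$
\log K_\ell(\mu)\le\rho\ell-\tfrac12\rho\kappa L_1T+CT+\sum_{a<T}\bar\varepsilon_N(\sigma^{n+aN}\omega),
$$
with $C$ independent of $N$. Now $L_1$ grows linearly in $N$, while $\E_\omega\bar\varepsilon_N=o(N)$. We fix $N$ so large that $C+\E_\omega\bar\varepsilon_N<\frac14\rho\kappa L_1$. By the law of large numbers, $K_\ell(\mu)\le e^{(\rho-c(N))\ell}$.

The rest of the law is a combination of translates of the law of $Y$, with total weight $\Prob(\cG^c)$. By a), its $K_\ell$ is at most $e^{-2c(N)\ell}K_\ell(Y)$. These two bounds contradict \eqref{eq.lower}. Hence $\rho=0$. \qed

\section{From subexponential growth to integrability}\label{s.core}

From now on the equation is also algebraic. We use two known theorems. The first is a consequence of the Subspace Theorem.

\medskip
\noindent\textbf{Theorem A1} (\cite{Ev}; \cite[Proposition~6.2.1]{EG}). \emph{Let $S$ be a finite set of places of a number field, containing the archimedean ones. Let $v\in S$, $r\ge1$ and $\varepsilon>0$. There is $c>0$ such that, for all $S$-integers $x_1,\ldots,x_r$ with no vanishing nonempty subsum,}
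$$
|x_1+\cdots+x_r|_v\ \ge\ c\,\max_a|x_a|_v\,\Bigl(\prod_{w\in S}\prod_a|x_a|_w\Bigr)^{-1}\Bigl(\prod_{w\in S}\max_a|x_a|_w\Bigr)^{-\varepsilon}.
$$

\noindent\textbf{Theorem A2} (Talagrand, Ledoux; \cite[Theorem~6.10]{BLM}). \emph{Let $F$ be a convex function of finitely many independent $[0,1]$-valued variables, with Euclidean Lipschitz constant $L$. Then $\Prob(F>\E F+t)\le e^{-t^2/(2L^2)}$ for $t>0$.}

\subsection{A smooth majorant of the mask}

For $u:\re^s\to[0,\infty]$, and with the convention $0\cdot\infty=0$, put
$$
P_\ell(u,\omega)=\log^+\sup_z\int_{z+M^\ell[0,1]^s}\exp\Bigl(-\sum_{0\le j<\ell}\omega_ju(M^{-j}\xi)\Bigr)d\xi\ \le\ \ell\chi .
$$

\begin{lemma}\label{l.U}
There is a smooth even function $V$ on the torus $(\re/\z)^{D\setminus\{0\}}$, comparable to the squared distance from $0$, such that $U(t)=V\bigl((d\cdot t)_d\bigr)$ satisfies
$$
|m|^2\le\exp(-U-c_0q^2)\quad\hbox{for some }c_0>0,\qquad\E_\omega P_\ell(U,\omega)=o(\ell).
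$$
\end{lemma}

\begin{proof}
Let $\Delta^{(r)}=(1-r)\Delta+r\delta_0$. Its mask is $m_r=(1-r)m+r$, and we put $u_r=-\log|m_r|^2$. Choose $\gamma<1$ and $\varepsilon>0$ such that $(M,\Delta^{(r)},\gamma^3\theta)$ is admissible for all $r\in[0,\varepsilon]$. Let $\omega'$ be a second Bernoulli sequence, independent of $\omega$, with mean $\gamma^3$. By Theorem~\ref{th.dim} and c), the expectation of $P_\ell(u_r,\omega\omega')$ is $o(\ell)$ for each $r$.

Let $\bar u$ be the mean of $u_r$ over $r\in[0,\varepsilon]$. By H\"older's inequality, $P_\ell(\gamma^3\bar u,\omega)$ is at most the mean of $P_\ell(u_r,\omega\omega')$ over $r$ and $\omega'$. Dominated convergence gives
\begin{equation}\label{eq.ubar}
\E_\omega P_\ell(\gamma^3\bar u,\omega)=o(\ell).
\end{equation}

For a complex-valued affine function $f$ on an interval, the mean of $\log|f|$ is at least $\log\max|f|$ minus an absolute constant. Hence $\bar u\le\min\{u_0,u_\varepsilon\}+C$. Since $m_\varepsilon-(1-\varepsilon)m_0=\varepsilon$, the function $\bar u$ is bounded. Also, $\bar u\le u_0/\gamma$ wherever $u_0\ge C'$, with $C'$ independent of $\varepsilon$. By \eqref{eq.mask},
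$$
1-|m_r|^2\le(1+C\varepsilon)(1-|m|^2).
$$
So $u_r\le u_0/\gamma$ wherever $u_0\le C'$, if $\varepsilon$ is small enough. Thus, for some $x_0\in(0,1)$,
$$
\gamma^3\bar u\le-\gamma^2\log\max\{|m|^2,x_0\}.
$$
Put $a=(1-\gamma)x_0$ and $U=-\gamma\log\bigl(a+(1-a)|m|^2\bigr)$. For $x\in[x_0,1]$,
$$
-\log\bigl(a+(1-a)x\bigr)\ge-\log x-\frac{a(1-x)}x\ge-\gamma\log x .
$$
Together with monotonicity in $x$, this gives $U\ge\gamma^3\bar u$. So \eqref{eq.ubar} holds for $U$. On the other hand, $U\le\gamma u_0$, and $u_0\ge cq^2$ by \eqref{eq.mask}. Hence $u_0\ge U+c_0q^2$. Finally, $V$ is obtained by replacing each $d\cdot t$ in the formula for $U$ by an independent variable.
\end{proof}

We fix this $U$. It is almost additive on symmetric random sums.

\begin{lemma}\label{l.energy}
Let $Z_a$ be independent symmetric random vectors whose series converges, and let $x=\sum_a\E\,U(Z_a)$. Then
$$
\E\,U\Bigl(\sum_aZ_a\Bigr)\le x+Cx^2\,{\bf 1}_{\{x\le\max V\}} .
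$$
\end{lemma}

\begin{proof}
The smooth function $V(y+y')+V(y-y')-2V(y)-2V(y')$ is even in each variable, and vanishes if $y=0$ or $y'=0$. By Taylor's formula it is at most $2C'V(y)V(y')$. Hence $1+C'\E\,U(\cdot)$ is submultiplicative on sums of independent symmetric vectors. So $1+C'\E\,U(\sum Z_a)\le e^{C'x}$, which proves the claim for $x\le\max V$. For larger $x$ the claim is trivial.
\end{proof}

\subsection{The structure of the sets $\{Q\le k\}$}

\begin{lemma}\label{l.window}
There is an integer $A\ge1$ with the following property. For every $b\ge1$ there is $L_0$ such that, for all integers $L\ge L_0$ and all $t$ with $1\le|t|\le\beta_1^L$,
$$
\sum_{0\le j<AL}q(M^jt)^2>b .
$$
\end{lemma}

It is essential that $A$ does not depend on $b$.

\begin{proof}
\emph{A rational model.} The rational span $\cV$ of the vectors $M^jd$, $j\ge0$, $d\in D$, has finite dimension $n_0$. Choose a basis $e_1,\ldots,e_{n_0}$ of $\cV$ among the vectors $M^jd$ with $j<n_0$. Put $\Phi t=(t\cdot e_l)_l\in\re^{n_0}$. Then $\Phi M=\tilde M\Phi$, where the rational matrix $\tilde M$ is defined by $Me_l=\sum_{l'}\tilde M_{ll'}e_{l'}$. This matrix is diagonalizable over $\co$, and its eigenvalues are conjugates of the $\beta_i$. The real span of $\cV$ is $M$-invariant, so it is a sum of axes. By (ii) it is $\re^s$. Hence $\Phi$ is injective.

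Call a row eigenvector $u$, with $u\tilde M=\gamma u$, \emph{good} if $\gamma$ is not an algebraic integer, or if $|\gamma|>1$ and $u\Phi=0$. We claim that
\begin{equation}\label{eq.W}
W:=\{x\in\q^{n_0}:\ ux=0\ \hbox{ for all good }u\}=\{0\}.
\end{equation}
Suppose not. The space $W$ is $\tilde M$-invariant. Let $x\in W\otimes\co$ be an eigenvector with eigenvalue $\gamma$. Then $\gamma$ is an algebraic integer, since otherwise all row eigenvectors would annihilate $x$. If $|\gamma|>1$, then $x$ is annihilated by all row eigenvectors with $u\Phi=0$. So $x\in\Phi(\co^s)$, and $x$ is a multiple of a vector in some $\Phi J_i$. Thus the eigenvalues of $\tilde M|_W$ of modulus larger than one are simple and form a set $\{\beta_i:i\in I\}$, with $\Phi J_i\subset W\otimes\re$ for $i\in I$. The set $I$ is nonempty because $W$ is rational.

To $y=\sum y_le_l\in\cV$ associate the functional $x\mapsto\sum y_lx_l$ on $W$. It determines $\pi_Iy$. The characteristic polynomial of $\tilde M|_W$ is integral. So the functionals of all sums $\sum_{j<n}M^jd_j$ lie in one lattice. In eigencoordinates they are $O(\beta_i^n)$ for $i\in I$, and $O(n)$ in the other coordinates. Hence $\pi_I\Delta_n$ has $O(n^{n_0}e^{n\chi_I})$ atoms. By (i) and (ii), it has at least $e^{n(\chi_I+c)}$ atoms for infinitely many $n$. This contradiction proves \eqref{eq.W}.

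We fix finitely many good vectors, with algebraic integer entries, whose span contains all good vectors.

\smallskip
\emph{Rounding.} Suppose that the sum in the lemma is at most $b$. Let $z_j\in\z^{n_0}$ be a nearest point to $\Phi M^jt$, and put $c_j=z_{j+1}-\tilde Mz_j$. These vectors have bounded denominators, and $|c_j|\le C\sum_{r=0}^{n_0}q(M^{j+r}t)$. So they lie in a fixed finite set, and at most $b'=\lceil Cb\rceil$ of those with $j<AL-n_0$ are nonzero.

Let $C_1$ and $g$ be large integers, chosen below. Only $g$ depends on $b$. Put $A=C_1+1$. If $L$ is large, the pigeonhole principle gives $n$ with
$$
C_1L+g\le n<AL-n_0,\qquad c_j=0\quad\hbox{for }n-g\le j<n .
$$

Let $u$ be one of the fixed good vectors, with eigenvalue $\gamma$. Work in a number field containing $\gamma$ and the entries of $u$. There is a place $v$ with $|\gamma|_v>1$ and $|uz_n|_v\le C$. Indeed, if $\gamma$ is not an algebraic integer, we take a non-archimedean place. Otherwise we take the given embedding into $\co$ and use $uz_n=u(z_n-\Phi M^nt)$. Fix $S\ni v$ such that $\gamma$ is an $S$-unit and all possible $uc_j$ are $S$-integers. We have
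$$
uz_n=\gamma^n\,uz_0+\sum_{j<n}\gamma^{n-j-1}\,uc_j .
$$
Assume $uz_n\ne0$, and delete a maximal vanishing subsum. At most $b'+1$ terms remain, and they have no vanishing subsum. Let $n_*\ge g$ be the largest remaining exponent of $\gamma$. We apply Theorem~A1, with $\varepsilon$ small and independent of $b$.

If the term $\gamma^nuz_0$ was deleted, we obtain
$$
C\ge|uz_n|_v\ge c(b)\,|\gamma|_v^{n_*}e^{-C\varepsilon n_*}\ge c(b)\,|\gamma|_v^{g/2}.
$$
If it remains, then $uz_0$ is a nonzero algebraic integer whose conjugates are at most $e^{CL}$. So $\prod_{w\in S}|uz_0|_w\le e^{CL}$ and $|uz_0|_v\ge e^{-CL}$. In this case
$$
C\ge|uz_n|_v\ge c(b)\,e^{-CL}\,|\gamma|_v^{(C_1L+g)/2},
$$
with $C$ independent of $b$. Both inequalities are false if first $C_1$ and then $g$ are chosen large enough.

Hence $uz_n=0$ for all good $u$, and $z_n=0$ by \eqref{eq.W}. But $|\Phi M^nt|\ge c\beta_s^n$, a contradiction for large $L$.
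\end{proof}

For $|\zeta|\ge1$ define the \emph{scale} $\scl(\zeta)=\max\{j\ge0:|M^{-j}\zeta|\ge1\}$. For $X\subset\re^s$ let
$$
B(X)=\{\scl(\xi-\xi'):\ \xi,\xi'\in X,\ |\xi-\xi'|\ge1\}.
$$

\begin{prop}\label{p.classes}
For every $\delta>0$ there is $C_\delta$ such that, for all $k\ge1$, the set $\{Q\le k\}$ is a union of at most $C_\delta e^{\delta k}$ bounded Borel sets $X$ with $\#B(X)\le C_\delta k$.
\end{prop}

\begin{proof}
Let $b$ be large, and take $L_0$ in Lemma~\ref{l.window} to be a power of two. Applied to $t=M^{L-e}\zeta$, that lemma gives, for $L\ge L_0$,
\begin{equation}\label{eq.window}
\scl(\zeta)\in[e-L,e)\quad\Longrightarrow\quad\sum_{e-(A+1)L<j\le e-L}q(M^{-j}\zeta)^2>b .
\end{equation}
Let $Q(\xi)\le k$ and $|\xi|\ge1$. Use \eqref{eq.window} with $e=\scl(\xi)+1$ and $L=(A+1)^rL_0$, $r=0,1,\ldots$. The ranges of summation are disjoint, so $\scl(\xi)<(A+1)^{k/b+1}L_0$. Thus $\{Q\le k\}$ is bounded. All scales of differences of its points lie in $[0,2^n)$, where $2^n\ge L_0$ and $n\le Ck/b+C(b)$.

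Put $A'=(A+1)(A+2)$. Consider the dyadic intervals $[e-L,e)\subset[0,2^n)$ with $L\ge L_0$. If $e\ge A'L$, attach to such an interval the two windows
$$
W_1=\bigl(e-(A+1)L,\ e-L\bigr],\qquad W_2=\bigl(e-A'L,\ e-(A+2)L\bigr].
$$
The interval is \emph{light of type $r$} for $\xi$ if $\sum_{j\in W_r}q(M^{-j}\xi)^2\le b/4$. All other intervals, including those with $e<A'L$, are \emph{heavy}. If an interval is light of the same type for $\xi$ and $\xi'$, then it does not contain $\scl(\xi-\xi')$. This follows from the subadditivity of $q$ and from \eqref{eq.window}, used with $L$ or with $(A+2)L$.

We count the heavy intervals for a given $\xi$. At most $A'(n+1)$ intervals have $e<A'L$. Mark each $j$ at which the partial sum of $Q(\xi)$ reaches or passes a new multiple of $b/4$. There are at most $4k/b$ marks. For a heavy interval with $e\ge A'L$, both windows contain a mark. So the gaps between consecutive marks that lie inside $(e-A'L,e)$ have total length at least $L$. Charge each such gap its length divided by $L$; the total charge from one interval is then at least one. A gap of length $l$ is charged only if $L>l/A'$, and by at most $A'$ intervals of each length. So it receives at most $2A'^2$ in total. The number of heavy intervals is therefore at most
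$$
n_1=Ck/b+C(b).
$$

Starting with $[0,2^n)$, bisect repeatedly every heavy interval longer than $L_0$. Label each leaf of the resulting tree as heavy or with one of its types. There are at most $4\cdot12^{n_1}$ labelled binary trees with at most $n_1$ inner vertices. Let $X$ consist of the points with a given labelled tree. Then $B(X)$ lies in the union of the heavy leaves, so $\#B(X)\le L_0n_1$. It remains to take $b$ large in terms of $\delta$.
\end{proof}

\subsection{Entropy between scales}

We use the Gaussian averaged entropy of Breuillard and Varj\'u \cite{BV}, written in terms of the mutual information $\mathrm I$. Let $Z$ be a bounded random vector and $\Gamma$ an independent standard Gaussian vector. Put
$$
\mathrm I_j(Z)=\mathrm I(Z;Z+M^j\Gamma),\qquad\cH_Z(j)=\mathrm I_j(Z)-\mathrm I_{j+1}(Z).
$$
Then $\mathrm I_j(Z)\to0$ as $j\to\infty$, and $\cH_{\pm M^{-a}Z}(j)=\cH_Z(a+j)$. The vector $\lfloor Z+\Gamma\rfloor-\lfloor Z\rfloor$ has bounded entropy, which gives
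\begin{equation}\label{eq.IH}
\mathrm I_j(Z)=H(\lfloor M^{-j}Z\rfloor)+O(1).
\end{equation}

\begin{lemma}\label{l.ent}
{\rm(1)} $\cH_Z(j)$ is nonnegative, translation invariant and concave in the law of $Z$. In particular, adding an independent summand does not decrease it.

{\rm(2)} If $Z$ takes values in $X$, then $\cH_Z(j)\le C\beta_s^{-2\,{\rm dist}(j,\,B(X)\cup\{0\})}$ for $j\ge0$.

{\rm(3)} For all $\omega$ and $\ell$,
$$
\sum_{0\le j<\ell}\bigl(\cH_Z(j)-\omega_j\,\E\,U(M^{-j}Z)\bigr)\le P_\ell(U,\omega)+C .
$$
\end{lemma}

\begin{proof}
Let $Z_1=Z+M^{j+1}\Gamma$ and $Z_2=Z+M^j({\rm Id}-M^{-2})^{-1/2}\Gamma'$, where $\Gamma'$ is another independent standard Gaussian vector. The inverse covariances of the two noises add up to $M^{-2j}$. Hence $\mathrm I_j(Z)=\mathrm I(Z;Z_1,Z_2)$, and $\cH_Z(j)=\mathrm I(Z;Z_2\,|\,Z_1)\ge0$. If the law of $Z$ is a mixture indexed by a random variable $\alpha$, then $\cH_Z(j)$ exceeds the average over the components by $\mathrm I(\alpha;Z_1,Z_2)-\mathrm I(\alpha;Z_1)\ge0$. This proves (1).

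Let $Z'$ be a conditionally independent copy of $Z$ given $Z_1$, and put $y=|M^{-j}(Z-Z')|$. The capacity bound for a Gaussian channel, applied conditionally on $Z_1$, gives $\cH_Z(j)\le C\,\E y^2$. Both $M^{-j-1}(Z_1-Z)$ and $M^{-j-1}(Z_1-Z')$ are standard Gaussian, so $\E y^4\le C$. If $r$ is the distance in (2), then always $y\le\beta_s^{1-r}$ or $y\ge\beta_s^r$. Hence $\E y^2\le\beta_s^{2-2r}+\beta_s^{-2r}\E y^4$, which proves (2).

The function $u(\xi)=\sum_{j<\ell}\omega_jU(M^{-j}\xi)$ is Lipschitz, uniformly in $\ell$ and $\omega$. By \eqref{eq.IH}, the left side in (3) is at most
$$
H\bigl(\lfloor Z\rfloor\,\big|\,\lfloor M^{-\ell}Z\rfloor\bigr)-\E\,u(\lfloor Z\rfloor)+C .
$$
Fix the value of $\lfloor M^{-\ell}Z\rfloor$. By Jensen's inequality, the conditional entropy minus the conditional mean of $u$ is at most $\log\sum_ze^{-u(z)}$, where $z$ runs over the possible values of $\lfloor Z\rfloor$. The corresponding unit cubes are covered by $3^s$ translates of $M^\ell[0,1]^s$. This proves (3).
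\end{proof}

For a bounded Borel set $X$ of positive measure put
$$
F_X(\omega)=\log\int_X\exp\Bigl(-\sum_{j\ge0}\omega_jU(M^{-j}\xi)\Bigr)d\xi .
$$

\begin{prop}\label{p.fold}
Let $C_0\ge1$ and $\delta>0$. For all sufficiently large integers $k$, every such set $X\subset\{Q\le k\}$ with $\#B(X)\le C_0k$ satisfies $\E_\omega F_X\le\delta k$.
\end{prop}

\begin{proof}
Let $\mu_\omega$ be the probability measure on $X$ with density proportional to the integrand. For $\xi$ with law $\mu_\omega$ put
$$
\cH_\omega(j)=\cH_\xi(j),\qquad e_\omega(j)=\E\,U(M^{-j}\xi),\qquad f(j)=\E_\omega\bigl(\cH_\omega(j)-\omega_je_\omega(j)\bigr).
$$
Since $U\le Cq^2$, we have $\sum_{j\ge0}e_\omega(j)\le Ck$. The differential entropy of $\xi$ equals $F_X(\omega)+\sum_j\omega_je_\omega(j)$, and it does not exceed $H(\lfloor\xi\rfloor)$. By \eqref{eq.IH}, for every integer $\ell\ge1$,
\begin{equation}\label{eq.split}
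\E_\omega F_X-C\ \le\ \sum_{j\ge0}f(j)\ =\ \frac1\ell\sum_{i=1}^{\ell-1}\ \sum_{0\le j<i}f(j)\ +\ \frac1\ell\sum_{a\ge0}\ \sum_{0\le j<\ell}f(a+j).
\end{equation}
Put $\Pi(\ell)=\max_{i\le\ell}\E_\omega P_i(U,\omega)$. By Lemma~\ref{l.U}, $\Pi(\ell)=o(\ell)$. By Lemma~\ref{l.ent}\,(3), the first term on the right of \eqref{eq.split} is at most $\Pi(\ell)+C$. Denote the second term by $\Sigma$.

Fix $\omega$ and $\tau\in(0,1]$. Take independent random variables $\xi_a,\epsilon_a$, $a\ge0$. Here $\xi_a$ has law $\mu_{\sigma^{-a}\omega}$, and $\epsilon_a$ takes the values $1,-1,0$ with probabilities $\frac\tau2,\frac\tau2,1-\tau$. Define the bounded random vector
$$
Z=\sum_{a\ge0}\epsilon_aM^{-a}\xi_a .
$$
Fix $j\ge0$ and put $x_a=\cH_{\sigma^{-a}\omega}(a+j)$. By Lemma~\ref{l.ent}\,(2), $\sum_a\sqrt{x_a}\le CC_0k$. The maximum of nonnegative numbers is at least their sum minus the sum of their pairwise minima. So Lemma~\ref{l.ent}\,(1) gives
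$$
\cH_Z(j)\ \ge\ \E\max_a|\epsilon_a|x_a\ \ge\ \tau\sum_ax_a-\tau^2\Bigl(\sum_a\sqrt{x_a}\Bigr)^2\ \ge\ \tau\sum_ax_a-CC_0^2\tau^2k^2 .
$$
Put $y_j=\sum_ae_{\sigma^{-a}\omega}(a+j)$. This number does not depend on $\tau$, and $\E_\omega y_j\le Ck$. By Lemma~\ref{l.energy},
$$
\E\,U(M^{-j}Z)\le\tau y_j+C(\tau y_j)^2\,{\bf 1}_{\{\tau y_j\le\max V\}} .
$$
Insert both estimates into Lemma~\ref{l.ent}\,(3), and note that $\omega_j=(\sigma^{-a}\omega)_{a+j}$. Taking $\E_\omega$ and dividing by $\tau\ell$, we obtain
$$
\Sigma\le\frac{\Pi(\ell)+C}{\tau\ell}+CC_0^2\tau k^2+\frac C\ell\sum_{0\le j<\ell}\E_\omega\Bigl[y_j\cdot\tau y_j\,{\bf 1}_{\{\tau y_j\le\max V\}}\Bigr].
$$
Average this over $\tau=2^i/\ell$, $0\le i<n$, where $2^n\le\ell$. For any $y\ge0$, the numbers $\tau y\,{\bf 1}_{\{\tau y\le\max V\}}$ add up to at most $2\max V$. Hence \eqref{eq.split} gives
$$
\E_\omega F_X\ \le\ 2\,\Pi(\ell)+C+CC_0^2\,\frac{2^nk^2}\ell+\frac{Ck}n .
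$$
Choose $n$ so that the last term is at most $\delta k/3$. Then put $\ell=\ell_0k$, with an integer $\ell_0\ge2^n$ so large that the third term is at most $\delta k/3$. Finally, $2\,\Pi(\ell_0k)+C\le\delta k/3$ for large $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{th.core}}

Take $U$ from Lemma~\ref{l.U}. For $X\subset\{Q\le k\}$, the formula for $F_X$ defines a convex function of the variables $\omega_j\in[0,1]$. Its partial derivatives are $-e_\omega(j)$, and
$$
\sum_je_\omega(j)^2\le\max V\,\sum_je_\omega(j)\le C_1k .
$$
Since $X$ is bounded, $F_X$ is a uniform limit of functions of finitely many variables with the same two properties. So Theorem~A2 applies. Integrating the tail bound gives
$$
\E_\omega e^{\eta F_X}\le4\exp\bigl(\eta\,\E_\omega F_X+C_1\eta^2k\bigr),\qquad\eta>0 .
$$

Given $c>0$, put $\eta=\min\{1,c/(2C_1)\}$ and $\delta=c\eta/8$. Let $\mathcal X_k$ be the family from Proposition~\ref{p.classes}, without its null sets. By Proposition~\ref{p.fold} and the boundedness of the sets $\{Q\le k\}$, there is $C$ such that $\E_\omega F_X\le\delta k+C$ for all $k\ge1$ and all $X\in\mathcal X_k$.

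The integral in Theorem~\ref{th.core} is at most $\sum_{k\ge1}e^{-c(k-1)}\sum_{X\in\mathcal X_k}e^{F_X}$. Since $\eta\le1$, the expectation of its power $\eta$ is at most
$$
\sum_{k\ge1}e^{-c\eta(k-1)}\sum_{X\in\mathcal X_k}\E_\omega e^{\eta F_X}\ \le\ C\sum_{k\ge1}e^{(-c\eta+2\delta+C_1\eta^2)k}\ \le\ C\sum_{k\ge1}e^{-c\eta k/4}\ <\ \infty .
$$
This proves Theorem~\ref{th.core}, and completes the proofs of Theorems~\ref{th.ac} and~\ref{th.l2}. \qed

\end{document}
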